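# Optimal robustness of Gaussian isoperimetry and noise stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A\subset\mathbb R^n$ have Gaussian measure $v$ and boundary measure $I(v)+\delta$, where $I$ is the Gaussian isoperimetric profile. We prove that $A$ differs from a half-space by a set of measure at most $C\sqrt{I(v)\,\delta}$, with $C$ an absolute constant. This is optimal for every $v$. It removes an unbounded factor from the estimate of Barchiesi, Brancolini and Julin, who left the optimal dependence on the volume open. We obtain it as a limit of a robust version of Borell's noise stability inequality that is optimal simultaneously in the dimension, the deficit, the volume and the correlation. We also prove, for every volume, the two-sided estimate for the noise stability deficit conjectured by Eldan.

## 1. Introduction

Among sets of a given Gaussian measure, half-spaces have the smallest boundary and the greatest stability under noise. A robustness theorem says how close to a half-space a nearly optimal set must be. Mossel and Neeman [17] gave the first such theorem with no dependence on the dimension, and the optimal dependence on the deficit was found later [2]. Our aim is an estimate that is optimal in all the parameters at once.

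### 1.1. Gaussian isoperimetry

Let $\gamma_n$ be the standard Gaussian measure on $\mathbb R^n$. Write $\phi$ and $\Phi$ for the density and distribution function of $\gamma_1$, and put $\bar\Phi=1-\Phi$ and $I=\phi\circ\Phi^{-1}$. The boundary measure $\gamma_n^+(A)$ is the supremum of $\int_A(\operatorname{div}w-x\cdot w)\,d\gamma_n$ over smooth compactly supported vector fields with $|w|\le1$. The isoperimetric inequality [7, 20] states that
$$\delta(A):=\gamma_n^+(A)-I(\gamma_n(A))\ge0 .$$
Its functional form, due to Bobkov [6], states that for smooth $f:\mathbb R^n\to[0,1]$,
$$\delta(f):=\mathbb E\sqrt{I^2(f)+|\nabla f|^2}-I(\mathbb Ef)\ge0 .$$
Carlen and Kerce [9] determined the equality cases.

Throughout, $A$ is measurable, $v=\gamma_n(A)\in(0,1)$ and $r=|\Phi^{-1}(v)|$, so that $I(v)=\phi(r)$. We measure the distance to half-spaces by
$$\alpha(A)=\min\{\gamma_n(A\Delta H): H\text{ a half-space with }\gamma_n(H)=v\}.$$
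We will also use the barycenter $b(A)=\int_Ax\,d\gamma_n$, and the elementary fact that half-spaces maximize its length:
$$|b(A)|\le I(\gamma_n(A)).\tag{1}$$

### 1.2. Borell's inequality

For $0<\rho<1$, let $X,Y$ be standard Gaussian vectors with $\mathbb EX_iY_j=\rho\delta_{ij}$. Put $U_\rho f(x)=\mathbb E[f(Y)\mid X=x]$, $S_\rho(f)=\mathbb E f(X)f(Y)$ and $S_\rho(A)=S_\rho(1_A)$. Borell [8] proved that if $H$ is a half-space of measure $v$, then
$$\delta_\rho(A):=S_\rho(H)-S_\rho(A)\ge0 .$$
Ledoux [15] showed that this gives the isoperimetric inequality as $\rho\to1$.

### 1.3. Robustness

Cianchi, Fusco, Maggi and Pratelli [10] proved that $\alpha(A)\le C(n,v)\sqrt{\delta(A)}$. The main theorem of [17] bounds the distance from $A$ to a half-space by $C\log^{-1/2}(1/\delta(A))$, with $C$ absolute. A polynomial rate followed in [18], and Eldan [12] reached the exponent $1/2$ up to a logarithm. The best estimate that we know of is the following.

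**Theorem 1.1** (Barchiesi, Brancolini and Julin [2]). *There is an absolute constant $C$ such that*
$$\alpha(A)^2\le C(1+r^2)\,I(v)\,\delta(A).$$

It is deduced from the inequality $I(v)-|b(A)|\le C(1+r^2)\delta(A)$, in which the factor $1+r^2$ is necessary. Whether Theorem 1.1 has the right dependence on $v$ is left open in [2, Remark 2].

For Borell's inequality, robustness was first proved in [18]. Eldan [12] showed that for small $\alpha=\alpha(A)$,
$$\delta_\rho(A)\ge c(v)\sqrt{1-\rho}\;\alpha^2/\log(1/\alpha).$$
He conjectured that the logarithm can be removed, and also conjectured a two-sided estimate, stated below as Theorem 1.6. Heilman [14] adapted the variational method of [2] to prove a modified form of this estimate, free of logarithms, and proved the conjectured form for $v=1/2$.

### 1.4. Our results: Optimal in every parameter

We show that the factor $1+r^2$ in Theorem 1.1 can be removed.

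**Theorem 1.2.** *There is an absolute constant $C$ such that for every $n$ and every $A\subset\mathbb R^n$,*
$$\alpha(A)^2\le C\,I(v)\,\delta(A).$$

For a small set, the natural question is when $\alpha(A)=o(v)$. Theorem 1.1 requires $\delta(A)/I(v)=o(r^{-4})$, while Theorem 1.2 requires only $o(r^{-2})$. The latter is the true threshold, as the union of two opposite half-spaces of measure $v/2$ shows.

The functional theorem of [17] improves in the same way.

**Corollary 1.3.** *For every smooth $f:\mathbb R^n\to[0,1]$,*
$$\inf_{a\in\mathbb R^n,\,b\in\mathbb R}\big(\mathbb E|f(X)-\Phi(a\cdot X+b)|\big)^2\le C\,I(\mathbb Ef)\,\delta(f).$$

Both statements follow from our main result.

**Theorem 1.4.** *There is an absolute constant $C$ such that for every $n$, every $A\subset\mathbb R^n$ and every $0<\rho<1$,*
$$\alpha(A)^2\le C\,\frac{\exp\big(-\rho r^2/(1+\rho)\big)}{\rho\sqrt{1-\rho}}\;\delta_\rho(A).$$

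Only the value of $C$ can be improved.

**Proposition 1.5.** *There is an absolute constant $c>0$ with the following property. For every $n\ge2$, $v$ and $\rho$, there are sets of measure $v$ with arbitrarily small $\alpha(A)>0$ for which the inequalities of Theorems 1.2 and 1.4 are reversed when $C$ is replaced by $c$.*

Finally, we prove Eldan's two-sided conjecture for all volumes, and without his smallness assumption. Let $H_A$ be the half-space of measure $v$ whose inner normal points along $b(A)$; if $b(A)=0$, any direction may be used.

**Theorem 1.6.** *Let $\varepsilon_\rho(A)=\mathbb E[(1_{H_A}-1_A)\,U_\rho1_{H_A}]$. There is a constant $c(v)>0$, depending only on $v$, such that for all $0<\rho<1$,*
$$c(v)(1-\rho)\,\varepsilon_\rho(A)\le\delta_\rho(A)\le2\varepsilon_\rho(A).$$

### 1.5. Proof techniques

We follow the overall plan of [17]: smooth $1_A$, compose with $\Phi^{-1}$, show that the resulting function $G$ is nearly linear, and undo the smoothing. That $G$ is Lipschitz is due to Bakry and Ledoux [1]. We study it along Brownian paths, as in Barthe and Maurey [5] and Eldan [12]. The tilted path measure of Section 3 is a Föllmer process; such processes were applied to the log-Sobolev deficit in [13]. For that deficit, a sharp dimension-free stability theorem was proved by other methods in [11].

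The new difficulty is to choose the half-space, because $H_A$ is the wrong one when $v$ is small. A component of $A$ of measure $v/r$ in an orthogonal direction turns the barycenter through an angle of order $1/r$. This moves $H_A$ by a measure of order $v$, although $\sqrt{I(v)\delta(A)}=o(v)$.

We therefore look for a *typical* value of $\nabla G$ instead of its mean, and truncate all errors at the scale $1/(1+r)$. The key step is a Poincaré inequality for bounded functions whose defect is linear in the deficit (Lemma 3.3). To undo the smoothing we use an exact identity for barycenters, which loses nothing in the exponent.

**Notation.** The letters $C,c$ denote positive absolute constants that may change from line to line, except in Section 6. The letter $Z$ denotes a standard normal variable independent of everything else.

## 2. The heat flow of a Lipschitz function

Fix a smooth $G:\mathbb R^n\to\mathbb R$ with $|\nabla G|\le1$. Define a continuous function $s$ by
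$$\Pr(G(X)+Z>y)=\bar\Phi\Big(\frac{y+s(y)}{\sqrt2}\Big).\tag{2}$$
If $G(x)=x\cdot\omega$ for a unit vector $\omega$, then $s\equiv0$.

Fix $y_0\in\mathbb R$ and let $\lambda=(y_0+s(y_0))/2$. For $t\in[0,1]$, put $\tau=2-t$ and
$$M(t,x)=\mathbb E\,\Phi\big(G(x+\sqrt{1-t}\,X)-y_0\big),\qquad h=\sqrt\tau\,\Phi^{-1}(M),$$
$$u=\nabla h,\qquad e=1-|u|^2,\qquad k=h/\tau,\qquad W=\tau^{-1/2}\phi(h/\sqrt\tau).$$
Let $B_t$ be a Brownian motion in $\mathbb R^n$ started at $0$, with filtration $\mathcal F_t$. A subscript $t$ denotes evaluation at $(t,B_t)$. Thus
$$h_0=-2\lambda,\qquad h_1=k_1=G(B_1)-y_0,\qquad u_1=\nabla G(B_1).$$
Since $\nabla M=Wu$, the process $W_tu_t$ is a martingale. Put $\overline W_t=\mathbb E[W_1\mid\mathcal F_t]$.

Let $L=\partial_t+\frac12\Delta$. From $LM=0$ we get $Lh=-ke/2$. Hence, for a smooth function $\psi(t,h)$, with primes denoting derivatives in $h$,
$$L\psi=\partial_t\psi+\tfrac12\psi''-\tfrac e2(\psi''+k\psi').$$
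In particular, for real constants $b$ and $p$,
$$LW=\frac{eW}{2\tau},\qquad L\big(W(k-p)^2\big)=\frac{|u|^2W}{\tau^2}+\frac{eW}{2\tau}(k-p)(3k-p),\tag{3}$$
$$L\,\Phi\Big(\frac{h+b}{\sqrt\tau}\Big)=\frac{b\,eW}{2\tau}\exp\Big(-bk-\frac{b^2}{2\tau}\Big).\tag{4}$$
These functions of $h$ are bounded with bounded derivatives, and we show next that $|u|\le1$. So the stochastic integrals in Itô's formula are true martingales.

**Lemma 2.1.** *We have $|u|\le1$ and*
$$W_t\le\overline W_t\le(1+e_t/2)W_t,\qquad \mathbb E\big[W_1(|u_1-u_t|^2+e_1)\mid\mathcal F_t\big]\le2W_te_t.$$

*Proof.* Given $B_t=x$, consider
$$\{(\xi,z)\in\mathbb R^{n+1}:z<G(x+\sqrt{1-t}\,\xi)-y_0\}.$$
This set has measure $M_t$ and barycenter $(\sqrt{1-t}\,W_tu_t,\,-\overline W_t)$. By (1),
$$\overline W_t^2+(1-t)W_t^2|u_t|^2\le(2-t)W_t^2 .$$
(This is the reverse Bobkov inequality of [4].) Also $W_t|u_t|=|\mathbb E[W_1u_1\mid\mathcal F_t]|\le\overline W_t$. Together these give $|u|\le1$ and $\overline W_t^2\le(1+e_t)W_t^2$.

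By (3), $W_t$ is a submartingale, so $W_t\le\overline W_t$. Finally, the conditional expectation in the statement equals
$$\overline W_t(1+|u_t|^2)-2W_t|u_t|^2\le W_t\big[(1+e_t/2)(2-e_t)-2(1-e_t)\big]\le2W_te_t .\qquad\square$$

Integrating (4) along the Brownian path gives
$$\bar\Phi\Big(\frac{y_0-b+s(y_0-b)}{\sqrt2}\Big)-\bar\Phi\Big(\frac{y_0-b+s(y_0)}{\sqrt2}\Big)=b\int_0^1\mathbb E\Big[e_tW_t\exp\Big(-bk_t-\frac{b^2}{2\tau}\Big)\Big]\frac{dt}{2\tau}.\tag{5}$$
Since $y_0$ and $b$ are arbitrary, **$s$ is nondecreasing**.

## 3. Approximation by a linear function

In this section we show that if $s$ is nearly constant on one interval of length two, then $G$ is nearly linear on a corresponding hyperplane.

**Proposition 3.1.** *Let $\sigma\ge\max(1,|\lambda|/2)$ and $0<\eta\le\sigma^{-2}$. Suppose that*
$$s(y_0+1)-s(y_0-1)\le\eta .$$
*Then there are a unit vector $\omega$ and a number $x_1\in[\lambda-1,\lambda+1]$ such that*
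$$\mathbb E\min\Big\{\sigma^{-2},\;1-\omega\cdot\nabla G(x)+\big(G(x)-x_1+s(y_0)\big)^2\Big\}\le C\eta ,$$
*where $x=x_1\omega+X'$ and $X'$ is a standard Gaussian vector in $\omega^\perp$.*

We assume the hypotheses of the proposition throughout the section. Define a probability measure on paths by
$$dQ=(W_1/\overline W_0)\,d\Pr .$$
Its density on $\mathcal F_t$ is $\overline W_t/\overline W_0$. By Lemma 2.1, this is within a factor $3/2$ of $W_t/W_0$.

### 3.1. First derivative bounds

**Lemma 3.2.** *We have*
$$\int_0^1\mathbb E\big[(\sigma^2+k_t^2)W_te_t\big]\,dt\le C\sigma^2\eta\,W_0,\qquad \int_0^1\mathbb E_Q\big[|u_1-u_t|^2+e_1+e_t\big]\,dt\le C\eta .$$

*Proof.* Take $b=\pm1$ in (5). Since $|\lambda|\eta\le2$, the left side has absolute value at most
$$C\eta\,\phi\big((2\lambda-b)/\sqrt2\big)\le C\eta W_0\exp(b\lambda).$$
Divide by $\exp(b\lambda)$ and add the two cases to get
$$\int_0^1\mathbb E[W_te_t\cosh(k_t+\lambda)]\,dt\le C\eta W_0 .$$
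The first claim follows because $\sigma^2+k^2\le C\sigma^2\cosh(k+\lambda)$. The second follows from the first and Lemma 2.1. $\square$

### 3.2. A Poincaré inequality with a defect

The law of $B_1$ under $Q$ need not have a good spectral gap. For bounded functions, however, the failure is controlled by $\sigma^2\eta$.

**Lemma 3.3.** *Let $\chi$ be a complex function of $B_1$ with $|\chi|\le1$. For $0\le t\le1/32$,*
$$\operatorname{Var}_Q(\chi)\le2\,\mathbb E_Q\operatorname{Var}_Q(\chi\mid\mathcal F_t)+C\sigma^2\eta .$$

*Proof.* We first bound the conditional covariance of $B_1$. Apply Itô's formula on $[t,1]$ to $W(k-p)^2$, with $p=k_t$. We use (3), the inequality $(k-p)(3k-p)\le5k^2+3p^2$, and the two bounds
$$\mathbb E[W_{t'}\mid\mathcal F_t]\le\overline W_t,\qquad \int_t^1\mathbb E\Big[\frac{e_{t'}W_{t'}}{2(2-t')}\,\Big|\,\mathcal F_t\Big]dt'=\overline W_t-W_t\le\frac{W_te_t}2 .$$
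The result is
$$\mathbb E[W_1(k_1-k_t)^2\mid\mathcal F_t]\le\overline W_t+\frac32k_t^2W_te_t+\frac52\int_t^1\mathbb E[k_{t'}^2W_{t'}e_{t'}\mid\mathcal F_t]\,dt'.$$
Since $|k_1u_1-k_tu_t|^2\le2(k_1-k_t)^2+2k_t^2|u_1-u_t|^2$, Lemma 2.1 now gives
$$\mathbb E_Q\big[|k_1u_1-k_tu_t|^2\mid\mathcal F_t\big]\le2+R_t,\tag{6}$$
where
$$\overline W_tR_t=7k_t^2W_te_t+5\int_t^1\mathbb E[k_{t'}^2W_{t'}e_{t'}\mid\mathcal F_t]\,dt'.$$
By Lemma 3.2, $\int_0^1\mathbb E_QR_t\,dt\le C\sigma^2\eta$.

Under $Q$, given $\mathcal F_t$, the logarithm of the density of $B_1$ has gradient $-k_1u_1-(B_1-B_t)/(1-t)$. Let $\zeta$ be a unit vector and put $D=\zeta\cdot(B_1-\mathbb E_Q[B_1\mid\mathcal F_t])$. Integration by parts gives
$$\frac{\mathbb E_Q[D^2\mid\mathcal F_t]}{1-t}=1-\mathbb E_Q\big[D\,\zeta\cdot(k_1u_1-k_tu_t)\mid\mathcal F_t\big],$$
where the term $k_tu_t$ may be inserted because $D$ is centered. Using $|xy|\le(x^2+y^2)/2$ and (6), we obtain
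$$\|\operatorname{Cov}_Q(B_1\mid\mathcal F_t)\|_{\rm op}\le4+R_t.\tag{7}$$

Now write $\mathbb E_Q[\chi\mid\mathcal F_t]=N(t,B_t)$ and $V(t)=\mathbb E_Q\operatorname{Var}_Q(\chi\mid\mathcal F_t)$. Differentiating the Gaussian kernel shows that
$$\nabla N(t,B_t)=\operatorname{Cov}_Q(\chi,B_1\mid\mathcal F_t)/(1-t).$$
For $t\le1/2$, the Cauchy–Schwarz inequality, (7) and $|\chi|\le1$ give
$$|\nabla N(t,B_t)|^2\le4(4+R_t)\operatorname{Var}_Q(\chi\mid\mathcal F_t)\le16\operatorname{Var}_Q(\chi\mid\mathcal F_t)+4R_t .$$
The process $N(t,B_t)$ is a bounded $Q$-martingale with quadratic variation $\int|\nabla N|^2dt$, and $V$ is nonincreasing. Therefore
$$V(0)-V(t)=\int_0^t\mathbb E_Q|\nabla N(t',B_{t'})|^2\,dt'\le16\,t\,V(0)+C\sigma^2\eta .$$
For $t\le1/32$, the first term on the right can be absorbed into the left. $\square$

### 3.3. A typical direction

**Lemma 3.4.** *There is a unit vector $\omega$ such that $q_t:=1-\omega\cdot u_t\ge0$ satisfies*
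$$\mathbb E_Q\min\Big\{\sigma^{-2},\;q_1+\int_0^1q_t\,dt\Big\}\le C\eta .$$

*Proof.* For $\zeta\in\mathbb R^n$, let $\chi=\exp(i\sigma\zeta\cdot u_1)$. Comparing $\chi$ with $\exp(i\sigma\zeta\cdot u_t)$ gives
$$\mathbb E_Q\operatorname{Var}_Q(\chi\mid\mathcal F_t)\le\sigma^2\,\mathbb E_Q(\zeta\cdot(u_1-u_t))^2 .$$
Apply Lemma 3.3, and average over $t\in[0,1/32]$ and $\zeta\sim\gamma_n$. If $u_1,u_1'$ are independent copies under $Q$, then Lemma 3.2 yields
$$\mathbb E\big[1-\exp(-\sigma^2|u_1-u_1'|^2/2)\big]\le C\sigma^2\eta .$$
Also $\mathbb E(1-|u_1'|^2)\le C\eta$. We can therefore fix a value $u'$ of $u_1'$ with
$$\mathbb E_Q\min\{\sigma^{-2},|u_1-u'|^2\}+1-|u'|^2\le C\eta .$$
Choose a unit vector $\omega$ with $|\omega-u'|=1-|u'|$. Then $\mathbb E_Q\min\{\sigma^{-2},|u_1-\omega|^2\}\le C\eta$. Since
$$2q_t=|u_t-\omega|^2+e_t\le2|u_1-\omega|^2+2|u_1-u_t|^2+e_t,\tag{8}$$
the claim follows from Lemma 3.2. $\square$

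### 3.4. Proof of Proposition 3.1

It remains to control the values of $G$, and to replace $Q$ by a Gaussian measure. A single stopping time does both.

Let $P^\lambda$ be the measure under which $\tilde B_t=B_t-\lambda t\omega$ is a Brownian motion. Put
$$w_t=h_t-\omega\cdot B_t+2\lambda ,$$
so that $w_0=0$ and $w_1=G(B_1)-\omega\cdot B_1+s(y_0)$. Let $T$ be the first time at which
$$|\omega\cdot\tilde B_t|=1,\qquad\text{or}\qquad|w_t|=\sigma^{-1},\qquad\text{or}\qquad\int_0^tq_{t'}\,dt'=\sigma^{-2},$$
with $T=1$ if there is no such time.

For $t\le T$ we have $h_t=-\lambda\tau+p_t$, where $p_t=\omega\cdot\tilde B_t+w_t$ and $|p_t|\le2$. Hence $|k_t|\le4\sigma$ and
$$\log\frac{W_t}{W_0}\ge\frac{\lambda^2t}2+\lambda p_t-2\ge\lambda\,\omega\cdot B_t-\frac{\lambda^2t}2-4 .$$
The last expression, without the $-4$, is the logarithm of the density of $P^\lambda$ on $\mathcal F_t$. Thus $P^\lambda\le CQ$ on $\mathcal F_T$. Lemma 3.4 then gives
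$$\mathbb E^\lambda\Big[\int_0^Tq_t\,dt+1_{\{T=1\}}\min\{\sigma^{-2},q_1\}\Big]\le C\eta.\tag{9}$$

By Itô's formula,
$$dw_t=(u_t-\omega)\cdot d\tilde B_t-(\lambda q_t+k_te_t/2)\,dt .$$
By the identity in (8), $|u_t-\omega|^2\le2q_t$, and up to time $T$ the drift is at most $C\sigma q_t$ in absolute value. Since $\sigma^2\int_0^Tq_t\,dt\le1$,
$$\mathbb E^\lambda w_T^2\le C\,\mathbb E^\lambda\int_0^Tq_t\,dt+C\sigma^2\,\mathbb E^\lambda\Big(\int_0^Tq_t\,dt\Big)^2\le C\eta.\tag{10}$$

Let $\mathcal E$ be the event that $|\omega\cdot\tilde B_t|<1$ for all $t\le1$. Then $P^\lambda(\mathcal E)\ge c$. On $\mathcal E\cap\{T<1\}$ we have $\sigma^{-2}\le w_T^2+\int_0^Tq_t\,dt$. So (9) and (10) imply
$$\mathbb E^\lambda\big[1_{\mathcal E}\min\{\sigma^{-2},q_1+w_1^2\}\big]\le C\eta .$$
Under $P^\lambda$, the component of $B_1$ orthogonal to $\omega$ is standard Gaussian and independent of the process $\omega\cdot\tilde B$. On $\mathcal E$ we have $|\omega\cdot B_1-\lambda|<1$. Conditioning on that process, we find a value $x_1$ of $\omega\cdot B_1$ with the required property. $\square$

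## 4. From the deficit to a half-space

We now prove Theorem 1.4. Both of its sides are unchanged by taking complements, so we assume that $v=\bar\Phi(r)\le1/2$. Put $\sigma=1+r$ and $\kappa=\sqrt{(1-\rho)/(1+\rho)}$. Let $\eta>0$ be any number such that
$$\delta_\rho(A)\le\rho\sqrt{1-\rho}\;\phi(r)\phi(\kappa r)\,\eta.\tag{11}$$
Since $\phi(r)/\phi(\kappa r)=\exp(-\rho r^2/(1+\rho))$, it suffices to prove that
$$\alpha(A)\le C\phi(r)\sqrt\eta.\tag{12}$$
We always have $\alpha(A)\le2v\le C\phi(r)/\sigma$. We may therefore assume that $\sigma^2\eta\le c_0$, for a small absolute constant $c_0$.

Let $\theta=\sqrt\rho/2$, $\theta'=\sqrt{1-\theta^2}$ and $A_x=\{\xi:\theta x+\theta'\xi\in A\}$. Define smooth functions $g$ and $G$ by
$$\gamma_n(A_x)=\Phi(g(x)),\qquad g=(\theta G-r)/\theta' .$$
Differentiating gives
$$b(A_x)=\phi(g(x))\,\nabla G(x).\tag{13}$$
By (1), $|\nabla G|\le1$. Let $s$ be the function associated with $G$ by (2).

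### 4.1. Finding a good level

**Lemma 4.1.** *There is $y_0\in[2\theta r,4\theta r+3]$ with*
$$s(y_0+1)-s(y_0-1)\le C\eta,\qquad|s(y_0)|\le C\sigma\eta .$$

*Proof.* Put $a=\sqrt{\rho/2}$ and $a'=\sqrt{1-a^2}$. Let $Z_1,Z_2$ be standard normals with correlation $\rho/(2-\rho)$, and define
$$f(y)=\Pr(\theta y+a'Z_1>r),\qquad j(y)=\Pr(\theta y+a'Z_1>r,\ \theta y+a'Z_2>r).$$
Then $j'(y)=2\Phi\big(\sqrt{1-\rho}\,(\theta y-r)/a'\big)f'(y)$.

We have $S_\rho(A)=\mathbb E\,S_{\rho_1}(A_X)$ with $\rho_1=(\rho-\theta^2)/\theta'^2$. The variables $(\theta Z+a'Z_i)/\theta'$ are standard normals with correlation $\rho_1$. So Borell's inequality, applied to each $A_x$, gives
$$S_\rho(A)\le\mathbb E\,j(G(X)+Z).$$
Moreover,
$$S_\rho(H)=\mathbb E\,j(\sqrt2Z),\qquad v=\mathbb Ef(G(X)+Z)=\mathbb Ef(\sqrt2Z).$$

We write these expectations as integrals of tail probabilities. Substitute $y=y(\xi)=\sqrt2(ar+a'\xi)$, and put
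$$\Delta(\xi)=\frac{\bar\Phi(y/\sqrt2)-\bar\Phi((y+s(y))/\sqrt2)}{\phi(y/\sqrt2)},\qquad w(\xi)=\Phi\big(\sqrt{1-\rho}\,(a\xi-a'r)\big).$$
Since $f'(y)\phi(y/\sqrt2)\,dy=a\phi(r)\phi(\xi)\,d\xi$, we get
$$\int\Delta\,\phi\,d\xi=0,\qquad 2a\phi(r)\int w\,\Delta\,\phi\,d\xi\le\delta_\rho(A).$$
The function $\Delta$ has the sign of $s$, which is continuous and nondecreasing. So $s(y(\xi_0))=0$ for some $\xi_0$, and $(w-w(\xi_0))\Delta\ge0$ everywhere. With $m=a\sqrt{1-\rho}\,\phi(\kappa r)$, (11) gives
$$\int|w-w(\xi_0)|\,|\Delta|\,\phi\,d\xi\le m\eta.\tag{14}$$

Completing the square shows that
$$w'(\xi)\phi(\xi)=m\,\phi(\beta(\xi-\xi_*)),\tag{15}$$
where $\beta^2=1+(1-\rho)a^2\in[1,9/8]$ and $\xi_*=(1-\rho)aa'r/\beta^2\in[0,ar]$. For $-2\le\xi\le\xi_*+3$ we have $|y|\le C\sigma$, and hence
$$|\Delta(\xi)|\ge c\min\{|s(y)|,\sigma^{-1}\}.\tag{16}$$
Let $\xi_1=3\xi_*/4$, $\xi_2=\xi_*+2$ and $y_i=y(\xi_i)$. We bound $s(y_2)$ from above and $s(y_1)$ from below.

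Suppose that $s(y_2)>0$, so that $\xi_0<\xi_2$. By (15),
$$\int_{\xi_2}^{\xi_2+1}(w-w(\xi_2))\,\phi\,d\xi=\int_{\xi_2}^{\xi_2+1}w'(z)\int_z^{\xi_2+1}\phi(\xi)\,d\xi\,dz\ge\frac{cm}{1+\xi_*}.$$
Restricting (14) to $[\xi_2,\xi_2+1]$ and using (16) gives $\min\{s(y_2),\sigma^{-1}\}\le C(1+\xi_*)\eta$. The right side is at most $Cc_0/\sigma$. So for small $c_0$,
$$s(y_2)\le C(1+\xi_*)\eta .$$

Suppose next that $s(y_1)<0$, so that $\xi_0>\xi_1$. For $z\in[\xi_1-1,\xi_1]$, (15) gives
$$w'(z)=m\exp\big(z^2/2-\beta^2(z-\xi_*)^2/2\big)\ge cm ,$$
because $(3/4)^2>(9/8)(1/4)^2$. Thus $w(\xi_0)-w(\xi)\ge cm$ for $\xi\in[-2,-1]$. Restricting (14) to this interval gives, in the same way,
$$s(y_1)\ge-C\eta .$$

The two bounds are trivial when the signs are the opposite ones. Hence $|s|\le C\sigma\eta$ on $[y_1,y_2]$, and $s$ increases there by at most $C(1+\xi_*)\eta$. This interval lies in $[2\theta r,4\theta r+3]$ and has length at least $2+\xi_*/4$. It therefore contains at least $c(1+\xi_*)$ nonoverlapping intervals of length two. Take $y_0$ to be the midpoint of the one on which $s$ increases least. $\square$

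For small $c_0$, this $y_0$ satisfies $|s(y_0)|\le1$, $s(y_0)^2\le\eta$ and $|\lambda|\le2\sigma$. So Proposition 3.1 applies with $C\eta$ in place of $\eta$. It gives a unit vector $\omega$ and $x_1\in[\theta r-2,2\theta r+3]$ such that
$$\mathbb E\min\{\sigma^{-2},\Xi(x_1\omega+X')\}\le C\eta,\qquad \Xi:=1-\omega\cdot\nabla G+(G-x_1)^2.\tag{17}$$

### 4.2. Undoing the smoothing

Let $H=\{z:z\cdot\omega>r\}$, which has measure $v$, and let $d(z)=|z\cdot\omega-r|$. Let $\mu_x$ be the law of $\theta x+\theta'X$. On the hyperplane $\{x\cdot\omega=x_1\}$ we have $\mu_x(H)=\Phi(g_H)$, where $g_H=(\theta x_1-r)/\theta'$.

Since $\theta\le1/2$, the range of $x_1$ gives $r/2-3/2\le r-\theta x_1\le\theta'^2r+1$. Consequently,
$$|g_H|\le C\sigma,\qquad\Phi(g_H)\le C\phi(g_H)/\sigma,\qquad-g_H/\theta'\le r+2.\tag{18}$$

**Lemma 4.2.** *If $x\cdot\omega=x_1$ and $\Xi(x)\le\sigma^{-2}$, then*
$$\int_{A\Delta H}d(z)\,d\mu_x(z)\le C\phi(g_H)\,\Xi(x).$$

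*Proof.* The integral equals $\int(1_H-1_A)(z\cdot\omega-r)\,d\mu_x$. Substitute $z=\theta x+\theta'\xi$, so that $z\cdot\omega-r=\theta'(\xi\cdot\omega+g_H)$. By (13), the integral is
$$\theta'\big[\phi(g_H)+g_H\Phi(g_H)-\phi(g)\,\omega\cdot\nabla G-g_H\Phi(g)\big]=\theta'\Big[\phi(g)(1-\omega\cdot\nabla G)+\int_g^{g_H}(g_H-t)\phi(t)\,dt\Big].$$
Now $|g-g_H|\le|G-x_1|\le\sigma^{-1}$. By (18), $\phi\le C\phi(g_H)$ between $g$ and $g_H$, and the claim follows. $\square$

### 4.3. Proof of Theorem 1.4

Use Lemma 4.2 where $\Xi\le\sigma^{-2}$, and the bound on $\mu_x(H)$ in (18) elsewhere. For every $x$ on the hyperplane, this gives
$$\int_{H\setminus A}\min\{\sigma^{-1},d(z)\}\,d\mu_x(z)\le C\phi(g_H)\min\{\sigma^{-2},\Xi(x)\}.$$
Average over $x=x_1\omega+X'$. The averaged measure is a product. It is standard Gaussian on $\omega^\perp$, and for $t\ge0$ the density of $z\cdot\omega$ at $r+t$ is
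$$\frac1{\theta'}\,\phi\Big(\frac t{\theta'}-g_H\Big)\ge\phi(g_H)\exp\big(-(r+2)t-\tfrac23t^2\big).$$
Let $p(t)=\Pr((r+t)\omega+X'\notin A)$. By (17),
$$\int_0^\infty p(t)\min\{\sigma^{-1},t\}\exp\big(-(r+2)t-\tfrac23t^2\big)\,dt\le C\eta.\tag{19}$$
The quantity to be bounded is
$$\gamma_n(H\setminus A)=\phi(r)\int_0^\infty p(t)\exp(-rt-t^2/2)\,dt .$$

We split this integral at $1/\sigma$. Since $0\le p\le1$, (19) gives
$$\Big(\int_0^{1/\sigma}p(t)\,dt\Big)^2\le2\int_0^{1/\sigma}t\,p(t)\,dt\le C\eta .$$
For the remaining range, the Cauchy–Schwarz inequality and (19) give
$$\Big(\int_{1/\sigma}^\infty p(t)\exp(-rt-t^2/2)\,dt\Big)^2\le C\sigma\eta\int_0^\infty\exp\big(-(r-2)t-\tfrac13t^2\big)\,dt\le C\eta .$$
Hence
$$\gamma_n(A\Delta H)=2\gamma_n(H\setminus A)\le C\phi(r)\sqrt\eta,\tag{20}$$
which proves (12). $\square$

## 5. Robust results for the boundary measure

*Proof of Theorem 1.2.* Ledoux's inequality [15] states that
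$$v-S_\rho(A)\le\frac{\arccos\rho}{\sqrt{2\pi}}\,\gamma_n^+(A).$$
For completeness, interpolating from $X$ to $Y$ by rotations gives $\mathbb E|f(X)-f(Y)|\le\sqrt{2/\pi}\,\arccos\rho\;\mathbb E|\nabla f|$ for smooth $f$. One applies this to $f=U_t1_A$, for which $\mathbb E|\nabla f|\le\gamma_n^+(A)$, and lets $t\to1$.

For a half-space of measure $v$, as $\rho\to1$,
$$v-S_\rho(H)=\int_\rho^1\frac{\exp(-r^2/(1+t))}{2\pi\sqrt{1-t^2}}\,dt\sim\frac{\arccos\rho}{\sqrt{2\pi}}\,I(v).$$
Therefore $\limsup_{\rho\to1}\delta_\rho(A)/\sqrt{1-\rho}\le\delta(A)/\sqrt\pi$. Now let $\rho\to1$ in Theorem 1.4. $\square$

*Proof of Corollary 1.3.* Replacing $f$ by $\epsilon+(1-2\epsilon)f$ and letting $\epsilon\to0$, we may assume that $0<f<1$. The set $A=\{(x,z):\Phi(z)<f(x)\}\subset\mathbb R^{n+1}$ has measure $\mathbb Ef$, and $\delta(A)=\delta(f)$.

Let $H$ be the half-space given by Theorem 1.2, and let $f_H(x)$ be the Gaussian measure of its section over $x$. Then $\mathbb E|f-f_H|\le\gamma_{n+1}(A\Delta H)$. The function $f_H$ has the form $\Phi(a\cdot x+b)$, or is an $L^1$ limit of such functions. $\square$

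*Proof of Proposition 1.5.* Assume that $v\le1/2$, and let $q(t)=\cos t-\exp(-1/2)$, which has Gaussian mean zero. For $0<\epsilon\le v/4$, the set
$$A_\epsilon=\{x:\Phi(x_1)<v+\epsilon q(x_2)\}$$
has measure $v$. The conditional measure of any half-space given $x_2$ is a monotone function of $x_2$. Since $q$ is at a positive $L^1(\gamma_1)$ distance from the monotone functions,
$$c\epsilon\le\alpha(A_\epsilon)\le2\epsilon .$$

Put $f=v+\epsilon q$. By concavity of $I$, we have $I(f)\ge I(v)/2$ and $\mathbb EI(f)\le I(v)$. Hence
$$\delta(A_\epsilon)\le\mathbb E\Big[I(f)+\frac{\epsilon^2q'^2}{2I(f)}\Big]-I(v)\le\frac{\epsilon^2}{I(v)} .$$
So Theorem 1.2 is optimal at every scale $\epsilon\le v/4$.

Next let $J(x,y)=\Pr(\Phi(X_1)<x,\Phi(Y_1)<y)$, so that $S_\rho(A_\epsilon)=\mathbb EJ(f(X_2),f(Y_2))$. At $(v,v)$,
$$J_{xy}=\frac{\phi(\kappa r)}{\sqrt{1-\rho^2}\,\phi(r)},\qquad J_{xx}=J_{yy}=-\rho J_{xy}.$$
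Let $\hat q_\ell$ be the coefficients of $q$ in the orthonormal Hermite basis. Taylor's formula gives
$$\delta_\rho(A_\epsilon)=\epsilon^2J_{xy}\sum_{\ell\ge1}(\rho-\rho^\ell)\hat q_\ell^2+o(\epsilon^2).$$
The sum is at most $\rho(1-\rho)\mathbb Eq'^2\le\rho(1-\rho)$. Hence
$$\delta_\rho(A_\epsilon)\le\epsilon^2\rho\sqrt{1-\rho}\,\frac{\phi(\kappa r)}{\phi(r)}+o(\epsilon^2),$$
which matches Theorem 1.4. $\square$

## 6. The two-sided estimate

In this section, constants may depend on $v$. We again assume that $v\le1/2$. The following lemma reduces Theorem 1.6 to the case $\rho\le1/2$. Its proof is a form of Eldan's comparison argument [12].

**Lemma 6.1.** *If $\rho\ge1/2$, then $\delta_\rho(A)\ge\sqrt{(1-\rho)/2}\;\delta_{1/2}(A)$.*

*Proof.* For $t<1$, write $\Pr(B_1\in A\mid\mathcal F_t)=\Phi(g_t)$. By (1), this martingale has quadratic variation $\phi(g_t)^2(1-\epsilon_t)\,dt/(1-t)$ with $\epsilon_t\ge0$. For a half-space, $\epsilon_t=0$.

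Let $K(t,m)$ be the noise stability, at correlation $(\rho-t)/(1-t)$, of a half-space of measure $m$. Then $K(\rho,m)=m^2$, and
$$\partial_m^2K(t,\Phi(g))=\frac{2\kappa_t\phi(\kappa_tg)}{\phi(g)},\qquad\kappa_t^2=\frac{1-\rho}{1+\rho-2t}.$$
When $A$ is a half-space, $K(t,\Phi(g_t))$ is a martingale, so $\partial_tK=-I(m)^2\partial_m^2K/(2(1-t))$. For general $A$, Itô's formula therefore gives
$$\delta_\rho(A)=\int_0^\rho\kappa_t\,\mathbb E[\phi(\kappa_tg_t)\phi(g_t)\epsilon_t]\,\frac{dt}{1-t}.$$
For $t\le1/2\le\rho$, the number $\kappa_t$ is decreasing in $\rho$ and lies in $[\sqrt{(1-\rho)/2},1]$. Comparing the integrands on $[0,1/2]$ proves the lemma. $\square$

*Proof of Theorem 1.6.* Let $H$ be any half-space of measure $v$, and let $d$ be the distance to $\partial H$. Put
$$f=1_H-1_A,\qquad\varepsilon(H)=\mathbb E[f\,U_\rho1_H],\qquad\Gamma_\rho(H)=\int_{A\Delta H}\min\{\rho^{-1},d\}\,d\gamma_n .$$
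Expanding $S_\rho(1_H-f)$ gives
$$\delta_\rho(A)=2\varepsilon(H)-S_\rho(f).\tag{21}$$
Since $S_\rho(f)\ge0$, the upper bound follows.

Because $\mathbb Ef=0$, we have $\varepsilon(H)=\int_{A\Delta H}|U_\rho1_H-p_0|\,d\gamma_n$, where $p_0$ is the value of $U_\rho1_H$ on $\partial H$. The formula $U_\rho1_H(x)=\Phi((\rho\,x\cdot\omega-r)/\sqrt{1-\rho^2})$, where $\omega$ is the inner normal of $H$, then shows that
$$\varepsilon(H)\le\frac{\rho\,\Gamma_\rho(H)}{\sqrt{1-\rho}},\qquad\text{and}\qquad\varepsilon(H)\ge c\rho\,\Gamma_\rho(H)\quad\text{if }\rho\le\tfrac12.\tag{22}$$
So it suffices to prove that $\Gamma_\rho(H_A)\le C\eta$ whenever (11) holds. By Lemma 6.1, and since $\Gamma_\rho$ is nonincreasing in $\rho$, we may assume that $\rho\le1/2$. Since $\Gamma_\rho\le1+r$, we may also assume that $\eta$ is small.

*Step 1: the half-space of Section 4.* Take $H$ and $\omega$ from Section 4.2. Lemma 4.2 and the trivial bound by $1$ give
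$$\int_{A\Delta H}\min\{1,d\}\,d\mu_x\le C\min\{\sigma^{-2},\Xi(x)\}.$$
Averaging as in Section 4.3, we obtain
$$\int_{(A\Delta H)\cap\{d\le1\}}d\;d\gamma_n\le C\eta .$$
For $x'\in\omega^\perp$, let $\ell(x')$ be the length of $\{t\in[-1,1]:(r+t)\omega+x'\in A\Delta H\}$. A subset of $\mathbb R$ of length $\ell$ has $\int|t|\,dt\ge\ell^2/4$. Hence $\mathbb E\,\ell(X')^2\le C\eta$.

Write $f=f_1+f_2$, with $f_1=f1_{\{d\le1\}}$, and let $m=\mathbb E|f_2|$. Then $m\le\Gamma_\rho(H)$, and $m\le C\sqrt\eta$ by (20). At correlation $1/2$, the joint density of the $\omega$-coordinates of $X$ and $Y$ is bounded. Therefore
$$S_{1/2}(f_1)\le C\,\mathbb E[\ell(X')\ell(Y')]\le C\eta ,$$
where $X',Y'$ are the components in $\omega^\perp$. By hypercontractivity [19], $S_{1/2}(f_2)\le\|f_2\|_{3/2}^2=m^{4/3}$. Since $\mathbb Ef=0$, the Hermite expansion gives $S_\rho(f)\le2\rho S_{1/2}(f)$.

Combining these bounds with (21) and (22), we get
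$$\Gamma_\rho(H)\le C\eta+Cm^{4/3}\le C\eta+C\eta^{1/6}\,\Gamma_\rho(H).$$
For small $\eta$, it follows that $m\le\Gamma_\rho(H)\le C\eta$.

*Step 2: passing to $H_A$.* For every unit vector $\zeta$,
$$\int_{A\Delta H}|x\cdot\zeta|\,d\gamma_n\le C\,\mathbb E\big[\ell(X')(1+|X'\cdot\zeta|)\big]+\sqrt m\le C\sqrt\eta.\tag{23}$$
Thus $|b(A)-\phi(r)\omega|\le C\sqrt\eta$, and the inner normal $\omega_A$ of $H_A$ satisfies $|\omega_A-\omega|\le C\sqrt\eta$. Finally,
$$\Gamma_\rho(H_A)\le\Gamma_\rho(H)+\int_{A\Delta H}|x\cdot(\omega_A-\omega)|\,d\gamma_n+\int_{H\Delta H_A}|x\cdot\omega_A-r|\,d\gamma_n .$$
The second term is at most $C\eta$ by (23). The third equals $\phi(r)(1-\omega\cdot\omega_A)\le C\eta$. $\square$

## 7. Conclusion

### 7.1. Open problems

- We have not determined the best numerical constants. For the barycentric distance and volumes near $0$ or $1$, the best constant was found by Barchiesi and Julin [3]. At $v=1/2$, is it true that $\gamma_n^+(A)^2+|b(A)|^2\ge1/\pi$? Equality holds for half-spaces, and asymptotically for centered balls as $n\to\infty$. The case $b(A)=0$ is related to the symmetric Gaussian isoperimetric problem; see [16].
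- What is the optimal form of Theorem 1.4 for two sets of different measures? Examples in [18] show that the dependence on $\rho$ must change.
- Does Theorem 1.2 hold for every probability measure that is more log-concave than $\gamma_n$? This is a sharp form of the second question in [17, Section 6.1].
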